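# The first inaccessible cardinal need not carry a Suslin tree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jensen proved that in $L$ an inaccessible cardinal $\kappa$ carries a $\kappa$-Suslin tree if and only if it is not weakly compact. We show, relative to large cardinals, that this is not a theorem of ZFC. Starting from GCH and a $\kappa^{++}$-supercompact cardinal $\kappa$, we force that $\kappa$ is the least inaccessible cardinal and there is no $\kappa$-Suslin tree. We also obtain a model with a proper class of inaccessibles, no Mahlo cardinals, and no Suslin tree on any inaccessible. Finally, we show that Woodin's Radin forcing models for the failure of $\diamondsuit_\kappa$ contain no $\kappa$-Suslin trees.

## 1. Introduction

A *$\kappa$-Suslin tree* is a tree of height $\kappa$ with no chain or antichain of size $\kappa$. "Inaccessible" means strongly inaccessible. A weakly compact cardinal carries no Suslin tree. We answer the following two questions affirmatively.

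1. Can an inaccessible cardinal that is not weakly compact carry no Suslin tree?
2. Can the least inaccessible cardinal carry no Suslin tree?

Both have been asked since at least 2014 [MO]. The intermediate case of a non-Mahlo inaccessible is mentioned in passing as open by Gitik, Hayut and Karagila [GHK], who do not pursue it.

### Previous results

Jensen [J] showed that both answers are negative in $L$. In ZFC, an inaccessible $\kappa$ carries a Suslin tree if $\diamondsuit$ holds on a nonreflecting stationary subset of $\kappa$. See Brodsky–Rinot [BR], and Hayut–Rinot–You [HRY] for a recent refinement.

In the other direction, the known results concern the failure of guessing principles.

- Woodin showed by Radin forcing that $\diamondsuit_\kappa$ can fail at an inaccessible (see [B]).
- Ben-Neria, Garti and Hayut [BGH] extended this to weak diamond, and Golshani [Go] obtained the failure of weak diamond at the least inaccessible.
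- Ben-Neria [B] and Ben-Neria–Zhang [BZ1, BZ2] combined the failure of diamond with stationary reflection, and treated further weakenings of diamond.

Failure of diamond does not in general exclude Suslin trees. To my knowledge, no inaccessible cardinal other than a weakly compact one had been shown, even consistently, to carry no Suslin tree.

### New results

**Theorem A.** Assume GCH and let $\kappa$ be $\kappa^{++}$-supercompact. In some forcing extension, $\kappa$ is both the least inaccessible and the least weakly inaccessible cardinal, and there is no $\kappa$-Suslin tree.

**Theorem B.** Under the same hypothesis, some forcing extension contains a transitive model of ZFC in which there is a proper class of inaccessible cardinals, there is no Mahlo cardinal, and no weakly inaccessible $\delta$ carries a $\delta$-Suslin tree.

**Theorem C.** Let $u$ be a measure sequence on $\kappa$ of length $\ell$, where $\operatorname{cf}(\ell)>\kappa$ and $\ell<2^\kappa$. After ordinary Radin forcing with $u$, the cardinal $\kappa$ is inaccessible and there is no $\kappa$-Suslin tree.

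In $L$, stationary reflection also characterizes weak compactness [J]. The two characterizations can fail together.

**Corollary D.** Relative to a supercompact cardinal, it is consistent that $\kappa$ is inaccessible, every family of fewer than $\kappa$ stationary subsets of $\kappa$ reflects simultaneously, there is no $\kappa$-Suslin tree, and $\kappa$ is not weakly compact.

We do not determine the exact consistency strength of these statements, and we do not obtain them together with GCH.

### Method and credit

Our construction resembles the one by which [GHK] make the least inaccessible measurable in ZF. They add a Radin club whose length keeps $\kappa$ regular but makes all its limit points singular, and they collapse the gaps. The ground model measures remain usable because each relevant object reduces to a small lower part of the forcing.

In ZFC the measures cannot survive, and we use no symmetric extension. A reduction to lower parts still yields a covering property (Lemma 6.2), whose proof extends Woodin's counting argument against diamond.

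The new step is to apply this covering property twice, first at every limit point of the club and then at $\kappa$. A Suslin tree guesses initial segments of subsets of $\kappa$ in a very weak sense. The first application turns this into a diamond-like prediction of ground model sets, and the second refutes that prediction. Rinot and Shalev [RS] earlier derived a different guessing principle from a Suslin tree.

The forcing is Radin forcing [Ra] with interleaved collapses, in the style of Cummings [C1] and Golshani [Go]. We prove the properties we need for our version. The proof of the Prikry property follows the usual pattern [Gi], and Lemma 5.1 is a version of a theorem of Mitchell [M].

Stronger conditions are smaller. A poset is $\theta$-closed if decreasing sequences of length less than $\theta$ have lower bounds. For a club $C\subseteq\delta$, $\operatorname{acc}(C)$ is the set of its limit points below $\delta$.

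## 2. A criterion for having no Suslin trees

For $\mathcal X\subseteq\mathcal P(\delta)$ and $\beta<\delta$, let $\mathcal X{\restriction}\beta=\{X\cap\beta:X\in\mathcal X\}$.

**Proposition 2.1.** Let $\delta$ be inaccessible, $C\subseteq\delta$ a club, and $\mathcal X\subseteq\mathcal P(\delta)$ nonempty. Suppose that there are families $\mathcal I_\alpha$, for $\alpha\in\operatorname{acc}(C)$, with the following properties.

**(a)** For every $\alpha\in\operatorname{acc}(C)$ and every $h\in\prod_{\beta\in C\cap\alpha}\mathcal X{\restriction}\beta$, some $E\in\mathcal I_\alpha$ includes the set
$$\{Y\in\mathcal X{\restriction}\alpha:\ Y\cap\beta=h(\beta)\text{ for unboundedly many }\beta\in C\cap\alpha\}.$$

**(b)** For every choice of sets $E_\alpha\in\mathcal I_\alpha$, there is $X\in\mathcal X$ such that $X\cap\alpha\notin E_\alpha$ for all sufficiently large $\alpha\in\operatorname{acc}(C)$.

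Then there is no $\delta$-Suslin tree.

*Proof.* Suppose that $T$ is $\delta$-Suslin. Let $T'$ be the set of nodes with $\delta$ many extensions. The levels of $T$ have size less than $\delta$. So $T'$ meets every level, and every node of $T'$ has extensions in $T'$ on all higher levels. Since there is no chain of size $\delta$, it has at least two such extensions on all sufficiently high levels.

Above each $t\in T'$ there are antichains of every size $\mu<\delta$. To see this, choose increasing levels $\langle\gamma_i:i\le\mu\rangle$, starting at the level of $t$, such that each node of $T'$ on level $\gamma_i$ has two extensions on level $\gamma_{i+1}$. Take $y\in T'$ above $t$ on level $\gamma_\mu$. For each $i<\mu$, take a node on level $\gamma_{i+1}$ that extends $y{\restriction}\gamma_i$ and differs from $y{\restriction}\gamma_{i+1}$. These nodes form an antichain.

For each $\beta\in C$ choose $t_\beta\in T'$ on level $\beta$. Since $2^{|\beta|}<\delta$, we can choose pairwise incomparable nodes
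$$t_{\beta,x}>_T t_\beta\qquad(x\in\mathcal X{\restriction}\beta).$$
For $\alpha\in\operatorname{acc}(C)$ and $\beta\in C\cap\alpha$, at most one $x$ satisfies $t_{\beta,x}\le_Tt_\alpha$. Let $h_\alpha(\beta)$ be this $x$ if it exists, and any member of $\mathcal X{\restriction}\beta$ otherwise. Apply (a) to $h_\alpha$ to get $E_\alpha$, and then apply (b) to get $X$. Put $s_\beta=t_{\beta,X\cap\beta}$.

If $s_\beta\le_Tt_\alpha$, then $h_\alpha(\beta)=X\cap\beta$. So for all sufficiently large $\alpha\in\operatorname{acc}(C)$, the set
$$\{\beta\in C\cap\alpha:s_\beta\le_Tt_\alpha\}$$
is bounded in $\alpha$. By Fodor's lemma, one bound $\gamma$ works for all $\alpha$ in a stationary set $S$. Shrink $S$ so that $\min S>\gamma$ and $s_\beta$ has height less than $\alpha$ whenever $\beta<\alpha$ are in $S$.

Let $\beta<\alpha$ be in $S$. If $s_\beta$ and $s_\alpha$ were comparable, then $s_\beta<_Tt_\alpha<_Ts_\alpha$, contrary to the choice of $\gamma$. So $\{s_\alpha:\alpha\in S\}$ is an antichain of size $\delta$, a contradiction. ∎

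## 3. Measure sequences with guides

For an ordinal $\alpha$ and an inaccessible $\beta>\alpha$, put
$$\theta(\alpha)=\bigl(2^{2^{|\alpha|+\aleph_0}}\bigr)^+,\qquad Q(\alpha,\beta)=\operatorname{Col}(\theta(\alpha),{<}\beta).$$
This poset is $\theta(\alpha)$-closed and $\beta$-c.c. If $\beta'$ is inaccessible and $\alpha<\beta'\le\beta$, then $Q(\alpha,\beta')=Q(\alpha,\beta)\cap V_{\beta'}$. A *guide on $\beta$* is a function $H$ with domain $\beta$ such that $H(\alpha)\in Q(\alpha,\beta)$ for all $\alpha$.

**Definition 3.1.** We define *systems* by recursion on $\kappa_w$. A system is a triple
$$w=(\kappa_w,\ K_w,\ \langle w(\xi):\xi<\ell_w\rangle).$$
Here $\kappa=\kappa_w$ is inaccessible, $K_w$ is a nonempty set of guides on $\kappa$, $\ell_w<\kappa^{++}$, and the $w(\xi)$ are pairwise distinct ultrafilters on $V_\kappa$.

Write $\mathcal F_w=\bigcap_{\xi<\ell_w}w(\xi)$, with $\mathcal F_w=\mathcal P(V_\kappa)$ if $\ell_w=0$. Write $w{\restriction}\xi$ for the triple obtained by keeping only the first $\xi$ ultrafilters. We require the following.

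- **(S1)** For all $\xi<\ell_w$ and $\gamma<\kappa$, $w(\xi)$ concentrates on systems $v$ with $\gamma<\kappa_v<\kappa$. If $f(v)\in V_{\kappa_v}$ for $w(\xi)$-almost all $v$, then $f$ is constant on a set in $w(\xi)$.
- **(S2)** For all $\xi<\ell_w$, $B\subseteq V_\kappa$ and $I:\kappa\to V_\kappa$,
$$B\in\mathcal F_{w\restriction\xi}\iff\{v:B\cap V_{\kappa_v}\in\mathcal F_v\}\in w(\xi),$$
$$I\in K_w\iff\{v:I{\restriction}\kappa_v\in K_v\}\in w(\xi).$$
- **(S3)** Given $H_a\in K_w$ for $a\in V_\kappa$, there is $H\in K_w$ such that
$$\{v:\forall a\in V_{\kappa_v}\ \ H(\kappa_v)\le H_a(\kappa_v)\}\in\mathcal F_w.$$
- **(S4)** Given dense open sets $D_\alpha\subseteq Q(\alpha,\kappa)$ for $\alpha<\kappa$, there is $H\in K_w$ such that
$$\{v:H(\kappa_v)\in D_{\kappa_v}\}\in\mathcal F_w.$$

Each $w{\restriction}\xi$ is again a system. There are fewer than $\theta(\alpha)$ systems $v$ with $\kappa_v=\alpha$, and they belong to $V_\beta$ for every inaccessible $\beta>\alpha$. By (S1), each $w(\xi)$ is closed under diagonal intersections $\{v:\forall a\in V_{\kappa_v}\ v\in A_a\}$, and is therefore $\kappa$-complete.

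A *pair for $w$* is a pair $(A,H)$, where $A\in\mathcal F_w$ is a set of systems and $H\in K_w$. Write $(A',H')\le(A,H)$ if $A'\subseteq A$ and $H'(\kappa_v)\le H(\kappa_v)$ for all $v\in A'$.

**Lemma 3.2.** Let $w$ be a system and $\kappa=\kappa_w$.

1. Given pairs $(A_a,H_a)$ indexed by elements of $V_\kappa$, there is a pair $(A,H)$ such that $v\in A_a$ and $H(\kappa_v)\le H_a(\kappa_v)$ whenever $v\in A$ and $a\in V_{\kappa_v}$ is an index. We call $(A,H)$ a *diagonal bound*. Any fewer than $\kappa$ pairs have a lower bound. In particular, a diagonal bound can be chosen below any prescribed pair.
2. Suppose that $(B_v,I_v)$ is a pair for $v$, for $w(\xi)$-almost all $v$. Then there is a pair $(B,I)$ for $w{\restriction}\xi$ such that $B_v=B\cap V_{\kappa_v}$ and $I_v=I{\restriction}\kappa_v$ for $w(\xi)$-almost all $v$.

*Proof.* For (1), use (S3) and a diagonal intersection. If the index set is an ordinal $\mu<\kappa$, discard the $v$ with $\kappa_v\le\mu$ to get a lower bound.

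For (2), let $B=\{a:\{v:a\in B_v\}\in w(\xi)\}$. Let $I(\alpha)$ be the value that $I_v(\alpha)$ takes almost everywhere, which exists by (S1). If one of the two equalities failed almost everywhere, then by (S1) a single element of $V_\kappa$ would witness the failure almost everywhere. This contradicts the definitions of $B$ and $I$. By (S2), $(B,I)$ is a pair for $w{\restriction}\xi$. ∎

**Proposition 3.3.** Suppose that $V_0$ satisfies GCH and that $\kappa$ is $\kappa^{++}$-supercompact in $V_0$. There is a forcing extension $V$ in which the following hold.

1. $2^\alpha=\alpha^{++}$ for every inaccessible $\alpha\le\kappa$, and $2^\mu\le\mu^{++}$ for every infinite $\mu$.
2. There are an elementary $j:V\to M$ with critical point $\kappa$, and a system $u$ with $\kappa_u=\kappa$ and $\ell_u=\kappa^++\kappa^+$, such that
$$u(\xi)=\{X\subseteq V_\kappa:u{\restriction}\xi\in j(X)\}\qquad(\xi<\ell_u).$$

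*Proof.* Let $\lambda=\kappa^{++}$, and let $j:V_0\to M_0$ be the ultrapower by a normal fine measure on $\mathcal P_\kappa\lambda$. Let $G_0$ be generic for the Easton support iteration of $\operatorname{Add}(\alpha,\alpha^{++})$ at the inaccessibles $\alpha<\kappa$. Let $g$ be generic over $V_0[G_0]$ for $\mathbb A=\operatorname{Add}(\kappa,\lambda)$. Put $V=V_0[G_0][g]$. By the usual arguments, cofinalities are preserved and (1) holds.

Present $\mathbb A$ as the partial functions from $\lambda\times\kappa$ to $V_\kappa$ of size less than $\kappa$. Here $V_\kappa$ is the same in $V_0[G_0]$ and in $V$. Thus $g$ gives functions $f_\xi:\kappa\to V_\kappa$ for $\xi<\lambda$.

We use the following standard facts from Silver's lifting argument [C2]. In $V$, the embedding lifts to $j:V_0[G_0]\to N$, where $N$ is closed under $\lambda$-sequences of $V$. The master condition $m=\bigcup j[g]$ belongs to $j(\mathbb A)$ and has domain $j[\lambda]\times\kappa$. In $V$, the poset $j(\mathbb A)$ is $\lambda^+$-closed, and only $\lambda^+$ of its dense subsets lie in $N$. So every extension of $m$ belongs to an $N$-generic filter $g^*\in V$. Any such filter gives a lift $j:V\to M=N[g^*]$, with $M$ closed under $\lambda$-sequences.

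*Choosing the lift.* Consider the functions $a\in V$ on $\kappa$ such that each $a(\alpha)$ is a maximal antichain of $Q(\alpha,\kappa)$. Their values lie in $V_\kappa$. By the $\kappa^+$-c.c. and a count of nice names, there is a list $\langle\dot a_\xi:\xi<\lambda\rangle$ such that $\dot a_\xi$ is an $\mathbb A{\restriction}\xi$-name for such a function, and each such function is the value of some $\dot a_\xi$.

In $V$ we build decreasing sequences $\langle q_\xi:\xi\le\lambda\rangle$ in $j(\mathbb A)$ and $\langle d_\xi:\xi<\lambda\rangle$ in $Q^*=Q(\kappa,j(\kappa))^N$. We maintain that
$$q_\xi\in j(\mathbb A{\restriction}\xi)\qquad\text{and}\qquad q_\xi\supseteq m{\restriction}(j[\xi]\times\kappa).$$
Start with $q_0=\varnothing$ and take unions at limits.

Given $q_\xi$, extend it within $j(\mathbb A{\restriction}\xi)$ to a condition $q'$ that decides $j(\dot a_\xi)(\kappa)$. The decided value is a maximal antichain of $Q^*$. Since $Q^*$ is $\lambda^+$-closed in $V$, we can choose $d_\xi$ below all earlier $d_\eta$ and below a member of this antichain. The column $j(\xi)$ of $q'$ is empty, so we may put
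$$q_{\xi+1}=q'\ \cup\ m{\restriction}(\{j(\xi)\}\times\kappa)\ \cup\ \{((j(\xi),\kappa),d_\xi)\}.$$

Now $q_\lambda\le m$. Lift $j$ using a generic filter that contains $q_\lambda$. Let $H_\xi(\alpha)=f_\xi(\alpha)$ if this value is in $Q(\alpha,\kappa)$, and $H_\xi(\alpha)=\varnothing$ otherwise. Then $j(H_\xi)(\kappa)=d_\xi$. Put $K=\{H_\xi:\xi<\lambda\}$.

*The system.* Put $K_u=K$, and define the $u(\xi)$ recursively by the formula in (2). Each $u{\restriction}\xi$ belongs to $M$, because $2^\kappa=\lambda$ and $M$ is closed under $\lambda$-sequences. Being a system on $\kappa$ is absolute between $V$ and $M$. We check by induction on $\xi\le\kappa^++\kappa^+$ that $u{\restriction}\xi$ is a system.

- (S1) and (S2) follow from the induction hypothesis and the equalities $j(B)\cap V_\kappa=B$ and $j(I){\restriction}\kappa=I$.
- (S3) holds because any $\kappa$ many of the $d_\eta$ lie above a single $d_\zeta$.
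- For (S4), choose maximal antichains $a(\alpha)\subseteq D_\alpha$, and choose $\zeta$ such that $a$ is the value of $\dot a_\zeta$. Then $d_\zeta$ lies below a member of $j(a)(\kappa)$, so $H_\zeta$ works.
- For distinctness, fix injections $\pi_\alpha:\alpha^{++}\to\mathcal P(\alpha)$ for the inaccessibles $\alpha<\kappa$, and let $\pi=j(\langle\pi_\alpha\rangle)_\kappa$. The set $\{v:\pi_{\kappa_v}(\ell_v)=\pi(\eta)\cap\kappa_v\}$ belongs to $u(\zeta)$ exactly when $\zeta=\eta$. ∎

## 4. The forcing

From now on, the sets $V_\alpha$, cardinal successors and the function $\theta$ are computed in the ground model $V$, unless stated otherwise.

A *block over* an ordinal $\rho$ is a tuple $(w,c,A,H)$ such that:

- $w$ is a system with $\kappa_w>\rho$, and $c\in Q(\rho,\kappa_w)$;
- $(A,H)$ is a pair for $w$;
- every $v\in A$ satisfies $\kappa_v>\rho$ and $c\in V_{\kappa_v}$.

Whenever we write down a block, we tacitly remove from $A$ the systems that violate the last requirement. The remaining set is still in $\mathcal F_w$.

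A condition in $\mathbb R(w,\rho)$ is a finite sequence of blocks
$$p=\langle(w_i,c_i,A_i,H_i):i\le n\rangle,\qquad w_n=w,$$
where block $0$ is over $\rho$ and block $i+1$ is over $\kappa_{w_i}$. The *points* of $p$ are $w_0,\dots,w_{n-1}$. Its last block is its *top block*. We identify a block with the corresponding condition of length one.

A condition $\langle(v_k,d_k,B_k,I_k):k\le m\rangle\in\mathbb R(w,\rho)$ *refines* the block $(w,c,A,H)$ over $\rho$ if:

1. $d_0\le c$;
2. for $k<m$, we have $v_k\in A$ and $d_{k+1}\le H(\kappa_{v_k})$;
3. for $k\le m$, we have $B_k\subseteq A$ and $I_k(\kappa_x)\le H(\kappa_x)$ for all $x\in B_k$.

Collapse conditions are always compared by reverse inclusion. We put $q\le p$ if $q$ is obtained by replacing each block of $p$ with a sequence that refines it. This is a preorder. The extension is *direct*, written $q\le^*p$, if the lengths are equal.

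Fix $w$ and $\rho$, and write $\kappa=\kappa_w$. A *lower part* $r$ is either the empty sequence or a member of some $\mathbb R(v,\rho)$ with $\kappa_v<\kappa$. Put $\gamma(r)=\rho$ in the first case and $\gamma(r)=\kappa_v$ in the second. We abbreviate
$$[r,c,A,H]=r^\frown(w,c,A,H).$$

We record four basic facts.

**(F1) Factoring.** The conditions that have $v$ as a point form an open set isomorphic to $\mathbb R(v,\rho)\times\mathbb R(w,\kappa_v)$. If $q$ refines $(w,c,A,H)$ and $v$ is a point of $q$, then the part of $q$ above $v$ refines $(w,H(\kappa_v),A,H)$.

**(F2) Adding points.** Call $v\in A$ *addable* to the block $(w,c,A,H)$ if $A\cap V_{\kappa_v}\in\mathcal F_v$ and $H{\restriction}\kappa_v\in K_v$. By (S2), the set of addable $v$ belongs to $\mathcal F_w$. For such $v$, the block is refined by
$$\langle(v,c,A\cap V_{\kappa_v},H{\restriction}\kappa_v),\ (w,H(\kappa_v),A,H)\rangle.$$
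This applies to any block of a condition $p$. We call the resulting extension $p+v$.

**(F3) Stems and sizes.** The *stem* of $p$ is $\langle c_0,w_0,\dots,c_{n-1},w_{n-1},c_n\rangle\in V_\kappa$. Conditions with the same stem are compatible, by Lemma 3.2(1). Hence $\mathbb R(w,\rho)$ is $\kappa^+$-c.c. Its size is at most $2^\kappa$. There are fewer than $\theta(\alpha)$ lower parts $r$ with $\gamma(r)=\alpha$, and they belong to $V_\beta$ for every inaccessible $\beta>\alpha$.

**(F4) The generic club.** Let $G$ be generic. Let $\Sigma$ be the set of points of members of $G$, and let $C=\{\kappa_v:v\in\Sigma\}$. For $v\in\Sigma$, let $G{\restriction}v$ be the induced $\mathbb R(v,\rho)$-generic filter, and put $G{\restriction}w=G$. Density gives the *tail property*:

> If $v\in\Sigma\cup\{w\}$ and $A\in\mathcal F_v$, then there is $\gamma<\kappa_v$ such that every $x\in\Sigma$ with $\gamma<\kappa_x<\kappa_v$ belongs to $A$.

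By this and (F2), $C\cap\kappa_v$ is unbounded in $\kappa_v$ exactly when $\ell_v>0$.

Also, $C$ is closed in $\kappa$. Indeed, suppose that $\rho<\delta<\kappa$ and that $\delta$ is not the cardinal of a point of $p$. Remove all $x$ with $\kappa_x\le\delta$ from the set in the first block of $p$ above $\delta$. The resulting condition forces that $C\cap\delta$ is bounded in $\delta$.

**Lemma 4.1 (Prikry property).** For every block $b=(w,c,A,H)$ over $\rho$ and every sentence $\varphi$ of the forcing language of $\mathbb R(w,\rho)$, some $b'\le^*b$ decides $\varphi$.

*Proof.* If $\ell_w=0$, shrink $A$ to $\varnothing$, after which all extensions are direct. So assume $\ell_w>0$. Put $\varphi_0=\varphi$ and $\varphi_1=\neg\varphi$.

*Step 1.* For each $(r,d)$ choose, if possible, a pair $(B,I)$ such that $[r,d,B,I]$ decides $\varphi$. Let $(A_0,H_0)\le(A,H)$ be a diagonal bound of the chosen pairs. By (F3), if any $[r,d,B,I]$ forces $\varphi_i$, then so does $[r,d,A_0,H_0]$.

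*Step 2.* Let $D_\alpha$ be the set of $d\in Q(\alpha,\kappa)$ with the following property. For each lower part $r$ with $\gamma(r)=\alpha$, either $[r,d,A_0,H_0]$ decides $\varphi$, or no $[r,d',A_0,H_0]$ with $d'\le d$ does. This set is an intersection of fewer than $\theta(\alpha)$ dense open sets, so it is dense open.

By (S4), take $(A_1,H_1)\le(A_0,H_0)$ with $H_1(\kappa_v)\in D_{\kappa_v}$ for all $v\in A_1$. Then:

> $(*)$ Suppose that $v\in A_1$, $r\in\mathbb R(v,\rho)$ and $d\le H_1(\kappa_v)$. If some $[r,d,B,I]$ forces $\varphi_i$, then $[r,H_1(\kappa_v),A_1,H_1]$ forces $\varphi_i$.

*Step 3.* Let $X(r,d,i)$ be the set of $v\in A_1$ for which there is a block $(v,d,B_v,I_v)$ over $\gamma(r)$ such that
$$p_v:=[\,r^\frown(v,d,B_v,I_v),\ H_1(\kappa_v),\ A_1,\ H_1\,]\ \Vdash\ \varphi_i.$$
Call a set *null* if it belongs to no $w(\xi)$. By diagonal intersection, take $A_2\subseteq A_1$ in $\mathcal F_w$ such that no $v\in A_2$ belongs to a null set $X(r,d,i)$ with $(r,d)\in V_{\kappa_v}$.

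Let $q\le(w,c,A_2,H_1)$ be of minimal length among the extensions that decide $\varphi$. Say $q\Vdash\varphi_i$. Suppose for a contradiction that $q$ has at least two blocks. Let $v_0$ be its last point, $d$ the collapse condition in the block of $v_0$, and $r$ the part of $q$ before that block.

By $(*)$, $v_0$ belongs to $X:=X(r,d,i)$. Since $v_0\in A_2$, we have $X\in w(\xi)$ for some $\xi$. Choose witnesses $(B_v,I_v)$ for $v\in X$. By Lemma 3.2(2), we may shrink $X$ within $w(\xi)$ so that $B_v=B\cap V_{\kappa_v}$ and $I_v=I{\restriction}\kappa_v$ for all $v\in X$, where $(B,I)$ is a pair for $w{\restriction}\xi$. Put
$$B^\circ=\{x\in B:B\cap V_{\kappa_x}\in\mathcal F_x\},\qquad X^+=\{x:\exists\zeta<\ell_x\ \ X\cap V_{\kappa_x}\in x(\zeta)\}.$$
By (S2), $B^\circ\in w(\eta)$ for $\eta<\xi$, and $X^+\in w(\eta)$ for $\eta>\xi$. So there is a pair $(A_3,H_3)\le(A_2,H_1)$ such that $A_3\subseteq B^\circ\cup X\cup X^+$ and $H_3(\kappa_x)\le I(\kappa_x)$ for all $x\in A_3$.

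The condition $q^*=[r,d,A_3,H_3]$ extends $(w,c,A_2,H_1)$ and is shorter than $q$. We reach a contradiction by showing that $q^*\Vdash\varphi_i$.

Let $s\le q^*$, and consider its points above $\gamma(r)$. If they all lie in $B^\circ$, add a point $v\in X$ to the top block. Otherwise let $x$ be the first one outside $B^\circ$. If $x\in X$, put $v=x$. If not, then $x\in X^+$, and by (F2) we can add a point $v\in X$ to the block of $x$.

In each case we have an extension of $s$ with a point $v\in X$ such that all points strictly between $\gamma(r)$ and $\kappa_v$ lie in $B^\circ$. Intersect with $B$ the sets in the blocks of these points and in the block of $v$. The result is a condition $s'\le s$. It has three parts:

- The part up to $\gamma(r)$ extends $r$.
- The next part, ending with the block of $v$, refines $(v,d,B_v,I_v)$. This is because its points and sets come from $B\cap A_3$, and $H_3(\kappa_x)\le I(\kappa_x)$ on $A_3$.
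- The part above $v$ refines $(w,H_1(\kappa_v),A_1,H_1)$, by (F1).

Thus $s'\le p_v$, and so $s'\Vdash\varphi_i$. ∎

**Lemma 4.2 (Reduction to a lower part).** Let $\mathbb L$ be a poset and $Z$ a set, both of size less than $\theta(\rho)$. Let $\dot y$ be an $\mathbb L\times\mathbb R(w,\rho)$-name for a subset of $Z$. For every block $b\in\mathbb R(w,\rho)$, there are $b'\le^*b$ and an $\mathbb L$-name $\tau$ such that $(r,b')\Vdash\dot y=\tau$ for all $r\in\mathbb L$.

*Proof.* A $\le^*$-decreasing sequence of fewer than $\theta(\rho)$ blocks has a lower bound, by the closure of $Q(\rho,\kappa)$ and Lemma 3.2(1). Regard the product as forcing first with $\mathbb R(w,\rho)$. By Lemma 4.1, some $b'\le^*b$ decides "$r\Vdash_{\mathbb L}\check z\in\dot y$" for every $(r,z)\in\mathbb L\times Z$. Let $\tau$ consist of the pairs $(\check z,r)$ for which the decision is positive. ∎

**Lemma 4.3.** Let $G$ be $\mathbb R(w,\rho)$-generic.

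1. If $v\in\Sigma$, and $Z\in V$ has size less than $\theta(\kappa_v)$ in $V$, then every subset of $Z$ in $V[G]$ belongs to $V[G{\restriction}v]$.
2. If $v\in\Sigma\cup\{w\}$ and $\ell_v>0$, then $\kappa_v$ is a strong limit cardinal in $V[G]$.

*Proof.* (1) Let $p$ have $v$ as a point, and let $\dot y$ name a subset of $Z$. We find an extension of $p$ forcing $\dot y\in V[G{\restriction}v]$. We argue by induction on the number of blocks above $v$, for all top systems at once. Let $x$ be the last point of $p$. By (F1), (F3) and Lemma 4.2, a direct extension of the top block reduces $\dot y$ to an $\mathbb R(x,\rho)$-name. If $x=v$ we are done. Otherwise apply the induction hypothesis in $\mathbb R(x,\rho)$.

(2) Given $\mu<\kappa_v$, choose $x\in\Sigma$ with $\mu<\kappa_x<\kappa_v$. By (1), all subsets of $\mu$ lie in $V[G{\restriction}x]$. This is an extension by a forcing of size less than $\kappa_v$, so $\kappa_v$ is inaccessible there. ∎

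## 5. Which points stay regular

**Lemma 5.1.** If $\operatorname{cf}(\ell_w)>\kappa=\kappa_w$, then $\mathbb R(w,\rho)$ forces that $\kappa$ is regular.

*Proof.* Write $\ell=\ell_w$ and $\mathbb R_\xi=\mathbb R(w{\restriction}\xi,\rho)$ for $\xi\le\ell$. These posets all have the same stems. Say that a condition *avoids* a set $S$ of stems if none of its extensions, in its own poset, has its stem in $S$.

**Claim.** If no condition of $\mathbb R_\ell$ avoids $S$, then for all sufficiently large $\xi<\ell$, no condition of $\mathbb R_\xi$ avoids $S$.

*Proof of the claim.* Let $N_\xi$ be the set of stems of those conditions of $\mathbb R_\xi$ that avoid $S$.

Suppose that $\xi<\zeta$ and that $p\in\mathbb R_\zeta$ avoids $S$. Then $p$ still avoids $S$ when its top system is replaced by $w{\restriction}\xi$. Indeed, any extension in $\mathbb R_\xi$ becomes an extension in $\mathbb R_\zeta$ with the same stem if we restore the top system and top pair of $p$. So the sets $N_\xi\subseteq V_\kappa$ decrease. Since $\operatorname{cf}(\ell)>\kappa$, they have a constant value $N$ for $\xi_0\le\xi<\ell$.

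The set $N$ is disjoint from $S$, and is closed under strengthening the last collapse condition of a stem. We must show that $N$ is empty.

Fix $t\in N$. As in Step 2 of Lemma 4.1, (S4) gives $H_t\in K_w$ such that, for $\mathcal F_w$-almost all $v$,
$$\exists d\le H_t(\kappa_v)\ \ t^\frown\langle v,d\rangle\in N\quad\Longrightarrow\quad t^\frown\langle v,H_t(\kappa_v)\rangle\in N.$$
We show that $A_t=\{v:t^\frown\langle v,H_t(\kappa_v)\rangle\in N\}$ belongs to $\mathcal F_w$.

Given $\eta<\ell$, choose $\xi$ with $\max(\eta,\xi_0)<\xi<\ell$, and choose $p\in\mathbb R_\xi$ that has stem $t$ and avoids $S$. We may assume that its top pair $(A,H)$ satisfies $H(\kappa_v)\le H_t(\kappa_v)$ on $A$. For $w(\eta)$-almost all $v$, the extension $p+v$ exists. It avoids $S$ and has stem $t^\frown\langle v,H(\kappa_v)\rangle$, so this stem is in $N$. Hence $A_t\in w(\eta)$.

Let $(A^*,H^*)$ be a diagonal bound of the pairs $(A_t,H_t)$ for $t\in N$. Suppose that $N\ne\varnothing$. Take a condition of $\mathbb R_{\xi_0}$ that avoids $S$, with lower part $r$ and last collapse condition $c$.

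Any extension of $[r,c,A^*,H^*]\in\mathbb R_\ell$ has a stem of the form $t_0{}^\frown\langle v_1,d_1,\dots,v_k,d_k\rangle$. Here $t_0$ comes from extensions of $r$ and $c$, so $t_0\in N$. Also $v_m\in A^*$ and $d_m\le H^*(\kappa_{v_m})$. Put $t_m=t_{m-1}{}^\frown\langle v_m,d_m\rangle$. Since $t_{m-1}\in V_{\kappa_{v_m}}$, induction gives $t_m\in N$ for all $m\le k$. So $[r,c,A^*,H^*]$ avoids $S$, a contradiction. This proves the claim.

Now let $\mu<\kappa$, let $\dot f$ name a function from $\mu$ to $\kappa$, and let $p\in\mathbb R_\ell$. For $i<\mu$, let $S_i$ be the set of stems of conditions that decide $\dot f(i)$. By the claim, there is $\xi<\ell$ such that no condition of $\mathbb R_\xi$ avoids any $S_i$. This reflects:

> $(**)$ For $w(\xi)$-almost all $v$, no condition of $\mathbb R(v,\rho)$ avoids any $S_i$.

Suppose not. By (S1) and Lemma 3.2(2), there are fixed $i,r,c$ and a pair $(B,I)$ for $w{\restriction}\xi$ such that
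$$r^\frown(v,c,B\cap V_{\kappa_v},I{\restriction}\kappa_v)$$
is a condition avoiding $S_i$, for almost all $v$. The condition $r^\frown(w{\restriction}\xi,c,B,I)$ has an extension whose stem is in $S_i$. Let $r'$ be its lower part and $c'$ its last collapse condition. For one of these $v$ with $(r',c')\in V_{\kappa_v}$, the condition $r'^\frown(v,c',B\cap V_{\kappa_v},I{\restriction}\kappa_v)$ extends the displayed one and has its stem in $S_i$. This contradiction proves $(**)$.

For $i<\mu$ and $t\in S_i$, choose $q_{i,t}\in\mathbb R_\ell$ with stem $t$ that forces $\dot f(i)=y_{i,t}$. Let $H_{i,t}$ be its top guide. Let $A_{i,t}$ be the set of $v$ that are addable to its top block and satisfy $\kappa_v>y_{i,t}$. Obtain $p^*\le^*p$ by strengthening the top pair to a diagonal bound of the pairs $(A_{i,t},H_{i,t})$. Choose $v$ that is addable to the top block of $p^*$, has $\kappa_v>\mu$, and is as in $(**)$.

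We show that $p^*+v$ forces $\operatorname{ran}\dot f\subseteq\kappa_v$. Let $i<\mu$, and let $s_0{}^\frown s_1\le p^*+v$ with $s_0\in\mathbb R(v,\rho)$. Extend $s_0$ so that its stem $t$ lies in $S_i$. Since $(i,t)\in V_{\kappa_v}$, we have $v\in A_{i,t}$. The part of $q_{i,t}+v$ in $\mathbb R(v,\rho)$ has stem $t$, so it is compatible with $s_0$. By (F1) and the choice of $p^*$, $s_1$ refines the top block of $q_{i,t}+v$. So $s_0{}^\frown s_1$ has an extension forcing $\dot f(i)=y_{i,t}<\kappa_v$. ∎

The next proof separates the measures by diagonal intersections, as in [GHK].

**Lemma 5.2.** If $0<\ell_w<\kappa_w^+$, then $\mathbb R(w,\rho)$ forces that $\kappa=\kappa_w$ is singular.

*Proof.* Fix a surjection $e:\kappa\to\ell_w$ and fix $i<\kappa$. For each $k$ with $e(k)\ne e(i)$, choose a set in $w(e(i))\setminus w(e(k))$. The diagonal intersection $Z_i$ of these sets belongs to $w(e(i))$ and to no other measure of $w$. By (S2),
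$$Z_i'=\{v\in Z_i:V_{\kappa_v}\setminus Z_i\in\mathcal F_v\}\in w(e(i)).$$
Hence $\{v:\exists i<\kappa_v\ \ v\in Z_i'\}\in\mathcal F_w$.

Suppose that $\kappa$ is regular in $V[G]$. By the tail property and Fodor's lemma, there is $i$ such that $S=\{\kappa_v:v\in\Sigma\cap Z_i'\}$ is stationary. Choose $v\in\Sigma\cap Z_i'$ such that $\kappa_v$ is a limit point of $S$. This contradicts the tail property at $v$, applied to $V_{\kappa_v}\setminus Z_i$. ∎

## 6. Covering

**Lemma 6.1.** Let $\ell_w>0$, and let $G$ be $\mathbb R(w,\rho)$-generic. Suppose that $h\in V[G]$ is a function on $C$ such that $h(\beta)$ belongs to the ground model set $V_{\beta+2}$ for each $\beta$. Then there is a function $F\in V$, defined on the systems in $V_{\kappa_w}$, such that:

- in $V$, $|F(v)|\le\kappa_v$ for all $v$;
- $h(\kappa_v)\in F(v)$ for all $v\in\Sigma$ with $\kappa_v$ sufficiently large.

*Proof.* Fix a name $\dot h$ and a condition $[r,c,A,H]$. We find a function $F$ and an extension of this condition that forces the conclusion.

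For $v\in A$, let $\dot y_v$ name $\{\dot h(\kappa_v)\}\cap\check V_{\kappa_v+2}$. By (F1), regard it as an $\mathbb R(v,\rho)\times\mathbb R(w,\kappa_v)$-name. Let $D_v$ be the set of $d\in Q(\kappa_v,\kappa_w)$ such that some block $(w,d,B,I)$ reduces $\dot y_v$ to an $\mathbb R(v,\rho)$-name, in the sense of Lemma 4.2. This set is open. It is dense by Lemma 4.2, because $\mathbb R(v,\rho)$ and $V_{\kappa_v+2}$ have size less than $\theta(\kappa_v)$.

For each $\alpha$, the intersection of the sets $D_v$ with $\kappa_v=\alpha$ is still dense open. So (S4) gives $(A_1,H_1)\le(A,H)$ with $H_1(\kappa_v)\in D_v$ for all $v\in A_1$. For each such $v$, choose a witnessing pair $(B_v,I_v)$ for $w$ and a witnessing name $\tau_v$. Let $(A_2,H_2)\le(A_1,H_1)$ be a diagonal bound of these pairs.

For $v\in A_2$, put
$$F(v)=\{z\in V_{\kappa_v+2}:\text{some condition of }\mathbb R(v,\rho)\text{ forces }\tau_v=\{\check z\}\}.$$
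Put $F(v)=\varnothing$ for other $v$. By the $\kappa_v^+$-c.c., $|F(v)|\le\kappa_v$.

Suppose that $[r,c,A_2,H_2]\in G$, and let $v\in\Sigma$ with $\kappa_v>\gamma(r)$. Then $v\in A_2$. By (F1), the part of $G$ above $v$ contains $(w,H_2(\kappa_v),A_2,H_2)$. This block extends $(w,H_1(\kappa_v),B_v,I_v)$. Hence $\{h(\kappa_v)\}=\tau_v^{G\restriction v}$, and so $h(\kappa_v)\in F(v)$. ∎

For an inaccessible $\beta$ of $V$, define in $V$
$$\mathcal I_\beta=\{E\subseteq\mathcal P(\beta):|E|\le\beta^+\}.$$

**Lemma 6.2 (Covering).** Let $u$ be a system with $\ell_u>0$, let $G$ be $\mathbb R(u,\rho)$-generic, and let $\delta\in\operatorname{acc}(C)\cup\{\kappa_u\}$. For every $h\in\prod_{\beta\in C\cap\delta}\mathcal I_\beta$ in $V[G]$, some $E\in\mathcal I_\delta$ includes the set
$$\{Y\in\mathcal P(\delta)^V:\ Y\cap\beta\in h(\beta)\text{ for unboundedly many }\beta\in C\cap\delta\}.$$

*Proof.* Write $\delta=\kappa_w$ with $w\in\Sigma\cup\{u\}$. Then $\ell_w>0$. Since $h$ is a subset of the ground model set $V_\delta$, Lemma 4.3(1) gives $h\in V[G{\restriction}w]$.

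Apply Lemma 6.1 to $G{\restriction}w$ and $h$ to get a function $F_0$. Put $F(v)=\bigcup(F_0(v)\cap\mathcal I_{\kappa_v})$. Then $F\in V$ and $|F(v)|\le\kappa_v^+$. Moreover, $h(\kappa_v)\subseteq F(v)$ for all $v\in\Sigma$ with $\kappa_v<\delta$ sufficiently large.

Work in $V$. For $\xi<\ell_w$, put
$$E_\xi=\{Y\subseteq\delta:\{v:Y\cap\kappa_v\in F(v)\}\in w(\xi)\}.$$
We show that $|E_\xi|\le\delta^+$. Fix injections $\pi_v:F(v)\to\kappa_v^+$. Order $E_\xi$ linearly by setting $Y\prec Y'$ if $\pi_v(Y\cap\kappa_v)<\pi_v(Y'\cap\kappa_v)$ for $w(\xi)$-almost all $v$.

Fix $Y'\in E_\xi$, and choose injections $\sigma_v:\pi_v(Y'\cap\kappa_v)\to\kappa_v$ for almost all $v$. If $Y\prec Y'$, then by (S1) the function $v\mapsto\sigma_v(\pi_v(Y\cap\kappa_v))$ is almost everywhere constant. Its constant value is below $\delta$ and determines $Y$. So each element of $E_\xi$ has at most $\delta$ predecessors, which gives $|E_\xi|\le\delta^+$.

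Since $\ell_w<\delta^{++}$, the set $E=\bigcup_{\xi<\ell_w}E_\xi$ belongs to $\mathcal I_\delta$. If $Y\in\mathcal P(\delta)^V\setminus E$, then $\{v:Y\cap\kappa_v\notin F(v)\}\in\mathcal F_w$. By the tail property, $Y\cap\beta\notin h(\beta)$ for all sufficiently large $\beta\in C\cap\delta$. ∎

## 7. Proofs of Theorems A and B

Let $V$, $j$ and $u$ be as in Proposition 3.3.

**Theorem 7.1.** Let $0<\ell\le\ell_u$, and let $G$ be $\mathbb R(u{\restriction}\ell,\omega)$-generic over $V$. Suppose that $\delta\le\kappa$ is weakly inaccessible in $V[G]$. Then $\delta\in\operatorname{acc}(C)\cup\{\kappa\}$. Moreover, in $V[G]$, $\delta$ is inaccessible and there is no $\delta$-Suslin tree.

*Proof.* Suppose that $\delta<\kappa$ and $\delta\notin\operatorname{acc}(C)$. Put
$$\alpha=\max((C\cap\delta)\cup\{\omega\}),\qquad\beta=\min(C\setminus\delta).$$
Then $\alpha<\delta\le\beta$. Proposition 3.3(1) gives $\theta(\alpha)\le\alpha^{+5}$. Since $\delta$ is a limit cardinal of $V$, it follows that $\theta(\alpha)<\delta$.

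The system $v\in\Sigma$ with $\kappa_v=\beta$ has length $0$. So some condition in $G$ has a block $(v,c,\varnothing,H)$ over $\alpha$. Below this block, the corresponding factor of the forcing is equivalent to $Q(\alpha,\beta)$ below $c$. Hence $V[G]$ has no cardinals strictly between $\theta(\alpha)$ and $\beta$. This is impossible, since $\delta$ is a limit cardinal of $V[G]$.

Thus $\delta\in\operatorname{acc}(C)\cup\{\kappa\}$. By Lemma 4.3(2), $\delta$ is inaccessible in $V[G]$.

We apply Proposition 2.1 in $V[G]$ to the club $C\cap\delta$, the family $\mathcal X=\mathcal P(\delta)^V$, and the ground model families $\mathcal I_\alpha$ of Section 6. Note that $\mathcal X{\restriction}\beta=\mathcal P(\beta)^V$.

For (a), apply Lemma 6.2 at $\alpha$ to the function $\beta\mapsto\{h(\beta)\}$.

For (b), let sets $E_\alpha\in\mathcal I_\alpha$ be given. Apply Lemma 6.2 at $\delta$ to the function that takes the value $E_\alpha$ at each $\alpha\in\operatorname{acc}(C\cap\delta)$ and the value $\varnothing$ elsewhere. This gives $E\in\mathcal I_\delta$. Since $2^\delta=\delta^{++}$ in $V$, there is $X\in\mathcal P(\delta)^V\setminus E$. Then $X\cap\alpha\notin E_\alpha$ for all sufficiently large $\alpha$.

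So there is no $\delta$-Suslin tree in $V[G]$. ∎

**Proof of Theorem A.** Take $\ell=\kappa^+$. By the definition of the measures from $j$, the set $A=\{v:\ell_v<\kappa_v^+\}$ belongs to $\mathcal F_{u\restriction\ell}$. Force with $\mathbb R(u{\restriction}\ell,\omega)$ below a block $(u{\restriction}\ell,\varnothing,A,H)$, so that $\Sigma\subseteq A$.

By Lemma 5.1, $\kappa$ is regular in $V[G]$, and by Lemma 4.3(2) it is inaccessible. Every member of $\operatorname{acc}(C)$ is $\kappa_v$ for some $v\in\Sigma$ with $0<\ell_v<\kappa_v^+$. By Lemma 5.2, it is singular already in $V[G{\restriction}v]$. Theorem 7.1 now shows that there is no weakly inaccessible cardinal below $\kappa$, and that there is no $\kappa$-Suslin tree. ∎

**Proof of Theorem B.** Take $\ell=\kappa^++\kappa^+$. By Lemmas 5.1 and 4.3(2), $\kappa$ is inaccessible in $V[G]$.

The set $\{v:\ell_v=\kappa_v^+\}$ belongs to $u(\kappa^+)$. By (F2) and density, it contains members $v$ of $\Sigma$ with $\kappa_v$ arbitrarily large below $\kappa$. For each such $v$, Lemma 5.1 shows that $\kappa_v$ is regular in $V[G{\restriction}v]$. By Lemma 4.3, it is inaccessible in $V[G]$.

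So $\kappa$ is an inaccessible limit of inaccessibles in $V[G]$. Let $\delta\le\kappa$ be the least such cardinal. Then $(V_\delta)^{V[G]}$ is a model of ZFC with a proper class of inaccessibles and no Mahlo cardinal. By Theorem 7.1, none of its weakly inaccessible cardinals carries a Suslin tree. ∎

## 8. Ordinary Radin forcing

In this section $V$ is arbitrary, and measure sequences and Radin forcing $\mathbb R_u$ have their usual meaning, with the indexing of [B]. Thus there are no guides or collapses, and $u(\xi)=\{X\subseteq V_\kappa:u{\restriction}\xi\in j(X)\}$ for an embedding $j:V\to M$ with critical point $\kappa$. We use the following standard facts ([Gi, §5.1]; see also [B, §1.1]).

- The measures are normal in the sense of (S1). The generic sequence $\Sigma$ gives a club $C$ and has the tail property.
- The forcing factors at each point $v$. The lower factor $\mathbb R_v$ is $\kappa_v^+$-c.c. and has size at most $2^{\kappa_v}$. All subsets of $\kappa_v$ in $V[G]$ lie in $V[G{\restriction}v]$.
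- Each $\mathbb R_w$ has the Prikry property, and the direct extension order on its top block is $\kappa_w$-closed.
- If $\operatorname{cf}(\ell_u)>\kappa$, then $\kappa$ remains inaccessible (Mitchell [M]).

With collapses and guides deleted, the proofs of Lemmas 4.2 and 6.1 use only these facts. So Lemma 6.1 holds for ordinary Radin forcing. In this setting it is essentially the first step of Woodin's argument against diamond.

**Proof of Theorem C.** Since $\ell<2^\kappa\le(2^\kappa)^M$, almost every $v$ satisfies $\ell_v<2^{\kappa_v}$. After removing an initial segment of $C$, we may assume that this holds at all its points. We apply Proposition 2.1 in $V[G]$ with $\mathcal X=\mathcal P(\kappa)^V$. For $v\in\Sigma$ we now use the family
$$\mathcal I_{\kappa_v}=\bigl\{E\subseteq\mathcal P(\kappa_v):|E|\le\max(\kappa_v,|\ell_v|)\bigr\},$$
computed in $V$.

For (a), let $\alpha=\kappa_w\in\operatorname{acc}(C)$ and let $h$ be given. Then $h\in V[G{\restriction}w]$. Lemma 6.1 gives $F\in V$ with $|F(v)|\le\kappa_v$ and $h(\kappa_v)\in F(v)$ on a tail of $\Sigma$ below $\alpha$. For $\xi<\ell_w$, define in $V$
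$$E_\xi=\{Y\subseteq\alpha:\{v:Y\cap\kappa_v\in F(v)\}\in w(\xi)\}.$$
Enumerate each $F(v)$ in order type at most $\kappa_v$. For $Y\in E_\xi$, the index of $Y\cap\kappa_v$ is almost everywhere constant, by normality, and this constant determines $Y$. So $|E_\xi|\le\alpha$. Hence $\bigcup_{\xi<\ell_w}E_\xi$ belongs to $\mathcal I_\alpha$, and by the tail property it is as required.

For (b), let sets $E_\alpha\in\mathcal I_\alpha$ be given. Apply Lemma 6.1 at $\kappa$ and take unions, as in Lemma 6.2. This gives $F\in V$ with $|F(v)|\le\max(\kappa_v,|\ell_v|)$ for all $v$, such that $E_{\kappa_v}\subseteq F(v)$ for all $v\in\Sigma$ with $\kappa_v\in\operatorname{acc}(C)$ sufficiently large. In $V$,
$$\Bigl|\bigcup_{\xi<\ell}j(F)(u{\restriction}\xi)\Bigr|\le\max(\kappa,|\ell|)<2^\kappa.$$
Choose $X\subseteq\kappa$ in $V$ outside this union. Then $\{v:X\cap\kappa_v\notin F(v)\}$ belongs to every $u(\xi)$, and the tail property gives (b). ∎

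**Proof of Corollary D.** By Laver's theorem [L], we may assume that $\kappa$ is supercompact and $2^\kappa=\kappa^{+3}$. Force with $\mathbb R_u$ for a measure sequence $u$ of length $\kappa^{++}$. By Theorem C, $\kappa$ is inaccessible and carries no Suslin tree.

Ben-Neria [B, §3] proved that if $\operatorname{cf}(\ell_u)\ge\kappa^{++}$, then in the extension every family of fewer than $\kappa$ stationary subsets of $\kappa$ reflects simultaneously. Woodin proved that if $\ell_u<2^\kappa$ and $\kappa$ remains regular, then $\diamondsuit_\kappa$ fails in the extension [B, §3]. Ben-Neria and Zhang [BZ1, Theorem 1.1] proved that if $\kappa$ is weakly compact in a Radin extension, then $\diamondsuit_\kappa$ holds there. So $\kappa$ is not weakly compact. ∎
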